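\documentclass[12pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorema}{Theorem A}
\newtheorem*{theoremb}{Theorem B}
\newtheorem*{theoremc}{Theorem C}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb Z}\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}\newcommand{\OK}{\mathcal O_K}
\newcommand{\e}{\mathbf e}\newcommand{\fe}{\mathfrak e}
\newcommand{\cE}{\mathcal E}\newcommand{\cT}{\mathcal T}
\newcommand{\hT}{\widehat{\mathcal T}}\newcommand{\hA}{\widehat A}
\newcommand{\hTh}{\widehat\Theta}\newcommand{\ho}{\widehat\omega}
\newcommand{\SL}{\operatorname{SL}}\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\NS}{\operatorname{NS}}\newcommand{\Hom}{\operatorname{Hom}}
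\newcommand{\tr}{\operatorname{tr}}\newcommand{\fin}{\mathrm{fin}}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{Triple product $L$-functions and arithmetic intersections of
Hirzebruch-Zagier divisors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We compute the arithmetic intersection number of any three
Hirzebruch-Zagier divisors on a Hilbert modular surface of prime
discriminant. On cuspidal classes it is the real part of the central
derivative of a triple product $L$-function. Pairing two cuspidal classes
with the bundle of modular forms gives the logarithmic derivative of a
symmetric square $L$-function. The formulas are exact, and they include
self-intersections.
\end{abstract}

\tableofcontents

\section*{Introduction}
\addcontentsline{toc}{section}{Introduction}

Let $K$ be a real quadratic field of prime discriminant $D$, with quadratic
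character $\chi$. Hirzebruch and Zagier \cite{HZ} computed all intersection
numbers of the curves $T(m)$ on the Hilbert modular surface of $K$. On an
integral model the corresponding problem concerns a cubic form. Bruinier,
Burgos Gil and K\"uhn \cite{BBK} constructed arithmetic divisors $\hT(m)$
and proved that their generating series $\hA(\tau)$ is modular. They also
evaluated $\hA(\tau)\cdot\ho^2$, where $\ho$ is the metrized bundle of
modular forms of weight one. Up to a factor $4$, this is the constant term
in $\tau_2$ and $\tau_3$ of
\[
\hA(\tau_1)\cdot\hA(\tau_2)\cdot\hA(\tau_3).
\]
In this paper we determine the whole product. Its cuspidal part is given by
central derivatives of triple product $L$-functions of newforms with
character $\chi$. These $L$-functions are not self-dual, and their
functional equation does not force them to vanish at the center.

The modularity theorem and the volume formula of \cite{BBK} have since been
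extended to other Shimura varieties, see \cite{Ho}, \cite{HM}, \cite{BH}.
Triple intersections belong to the arithmetic Siegel-Weil formula proposed
by Kudla \cite{Ku}. For Hilbert modular surfaces, the terms indexed by
non-singular matrices are known at good odd primes \cite{KR}, \cite{Te},
\cite{LZ} and at infinity \cite{BY}, \cite{GS}; see also \cite{Li}. In the
split case $K=\Q\oplus\Q$ the relation with triple product $L$-functions
was conjectured by Gross and Kudla \cite{GKu} and studied in \cite{YZZ},
and Chen and Zhu \cite{CZ} have recently treated the arithmetic Siegel-Weil
formula in that case. To our knowledge the formulas below are new.

Our proof uses the modularity of $\hA$ to move the three divisors to
compact ones without a common point. Their intersection is then compared
with a Siegel Eisenstein series of genus three, place by place. The
comparison has to include the primes $2$ and $D$. It also has to include
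the singular indefinite Fourier coefficients, which are not removed by
moving the divisors.

\medskip

The sections are arranged as follows. Section 1 recalls the Green functions
of \cite{Br} and \cite{BBK}. Section 2 contains the moving lemma, a variant
of the density results in \cite[\S4.2]{BBK}. In Section 3 we evaluate
Garrett's integral \cite{Ga} for our Eisenstein series, including its Euler
factor at $D$. Star products are computed in Section 4. Here we follow an
idea of Garcia and Sankaran \cite{GS}, who combine a lowering operator with
the Siegel-Weil formula. In Section 5 the finite intersections are reduced,
uniformly in the prime, to the theorem of Gross and Keating \cite{GKe}.
Section 6 contains the proofs of the following theorems.

\medskip

We use the real valued intersection numbers of \cite[\S6.2]{BBK},
normalized so that the geometric self-intersection of $\ho$ is
$\zeta_K(-1)$. We extend them $\R$-linearly. Let $\mathcal B$ be the set of
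normalized newforms $f=\sum a_f(m)q^m$ in $S_2(D,\chi)$. Write $\bar f$ for
the form with conjugate coefficients, and
$(f,g)=\int_{\Gamma_0(D)\backslash\HH}f(\tau)\overline{g(\tau)}\,dx\,dy$.
Put
\[
\sigma_m(s)=m^{(1-s)/2}\sum_{d\mid m}d^s\big(\chi(d)+\chi(m/d)\big),
\qquad k_m=-\frac{\sigma_m(1)}{L(-1,\chi)} .
\]
By \cite[Theorem A]{BBK}, the series $\hA=-\frac12\ho+\sum_{m>0}\hT(m)q^m$
is a modular form in the plus space $M_2^+(D,\chi)$ with values in the
arithmetic Chow group. The classes $\hTh_f=(\hA,f)=\hTh_{\bar f}$ therefore
satisfy
\begin{equation}\label{dec}
\hT(m)=k_m\,\ho+\sum_{f\in\mathcal B}t_f(m)\,\hTh_f,\qquad
t_f(m)=\frac{\Re a_f(m)}{(f,f)} .
\end{equation}
In this notation \cite[Theorem B]{BBK} states that
\begin{equation}\label{old}
\hTh_f\cdot\ho^2=0,\qquad
\ho^3=-\zeta_K(-1)\Big(\frac{\zeta_K'(-1)}{\zeta_K(-1)}
+\frac{\zeta'(-1)}{\zeta(-1)}+\frac32+\frac12\log D\Big).
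\end{equation}

Our $L$-functions are classically normalized and carry no gamma factors.
With $\alpha_f=a_f(D)/\sqrt D$, the Euler factors at $D$ of
$L(s,f\otimes g\otimes h)$ and $L(s,\Sym^2f)$ are
\[
\prod_{\substack{e\in\{\pm1\}^3\\ e_1e_2e_3=1}}
\big(1-\alpha_f^{e_1}\alpha_g^{e_2}\alpha_h^{e_3}D^{3/2-s}\big)^{-1}
\qquad\text{and}\qquad
\prod_{\pm}\big(1-\alpha_f^{\pm2}D^{1-s}\big)^{-1}.
\]

\begin{theorema}
For all $f,g,h\in\mathcal B$ we have
\[
\hTh_f\cdot\hTh_g\cdot\hTh_h
=\frac1{2^8\pi^5}\,\Re L'(2,f\otimes g\otimes h).
\]
\end{theorema}

\begin{theoremb}
Let $f,g\in\mathcal B$. Then $\hTh_f\cdot\hTh_g\cdot\ho=0$ unless
$g\in\{f,\bar f\}$, and
\[
\hTh_f^2\cdot\ho=-\frac{(f,f)L(2,\Sym^2f)}{8\pi^3}
\left(\frac{L'(2,\Sym^2f)}{L(2,\Sym^2f)}+1+2\Gamma'(1)
+\log\frac{\sqrt D}{4\pi^2}\right).
\]
\end{theoremb}

\begin{theoremc}
For all positive integers $m_1,m_2,m_3$ we have in $\R$:
\begin{align*}
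\hT(m_1)\cdot\hT(m_2)\cdot\hT(m_3)
&=k_{m_1}k_{m_2}k_{m_3}\,\ho^3
+2\sum_{i\in\Z/3}k_{m_i}\sum_{f\in\mathcal B}
t_f(m_{i+1})t_f(m_{i+2})\,\hTh_f^2\cdot\ho\\
&\quad+\frac1{2^8\pi^5}\sum_{f,g,h\in\mathcal B}
t_f(m_1)t_g(m_2)t_h(m_3)\Re L'(2,f\otimes g\otimes h),
\end{align*}
where $\ho^3$ and $\hTh_f^2\cdot\ho$ are given by \eqref{old} and Theorem B.
\end{theoremc}

The divisors in Theorem C may coincide, and they may pass through the
cusps. The sums over $\mathcal B$ are empty only for $D=5,13,17$. As in
\cite{BBK}, composite discriminants are not treated.

\section{Green functions and Poincar\'e series}

\subsection{Arithmetic Hirzebruch-Zagier divisors}

Let $X=\SL_2(\OK)\backslash\HH^2$. Points and integrals on $X$ are counted
in the orbifold sense for $\SL_2(\OK)/\{\pm1\}$. The curvature form $\omega$
of $\ho$ is the sum of the forms $dx\,dy/4\pi y^2$ on the two factors, and
$\int_X\omega^2=\zeta_K(-1)$. We write $\e(z)=e^{2\pi iz}$ and
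$dd^c=\frac i{2\pi}\partial\bar\partial$.

Let $V$ be the space of matrices
$x=\left(\begin{smallmatrix}a&\nu\\ \nu'&b\end{smallmatrix}\right)$ with
$a,b\in\Q$ and $\nu\in K$, with quadratic form $Q=\det$. Let $L$ be the
lattice of integral matrices and $L'$ its dual, so that
$L'/L=\mathfrak d^{-1}/\OK$ with $\mathfrak d=(\sqrt D)$. For
$z\in\HH^2$ put
\[
R(x,z)=\frac{|az_1z_2+\nu z_1+\nu'z_2+b|^2}{4\Im z_1\Im z_2},\qquad
u(x,z)=\frac{R(x,z)}{Q(x)} .
\]
The form $Q+2R$ is positive definite. If $\chi(m)=1$, there are two classes
$\pm\mu\in L'/L$ with $Q(\mu)\equiv m/D$. We choose one, and let $\Omega_m$
be the set of $x\in\mu+L$ with $Q(x)=m/D$. Then $T(m)$ is the image of the
curves $R(x,\cdot)=0$ for $x\in\Omega_m$. We call $m$ \emph{anisotropic} if
it is square-free, satisfies $\chi(m)=1$, and has a prime factor inert in
$K$. In that case $T(m)$ is compact.

Let $\mathsf Q_s$ be the Legendre function of the second kind. The series
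\[
\Phi_m(z,s)=2\sum_{x\in\Omega_m}\mathsf Q_{s-1}\big(1+2u(x,z)\big)
\]
is an eigenfunction of both Laplacians with eigenvalue $s(s-1)$. It
continues to $\Re s>3/4$, with a simple pole of residue $k_m$ at $s=1$. The
Green function $G_m$ of $\hT(m)$ is defined by
\[
2G_m=\lim_{s\to1}\Big(\Phi_m(z,s)-\frac{k_m}{s-1}\Big)
-k_m\Big(2\frac{\sigma_m'(1)}{\sigma_m(1)}+C\Big),
\]
with a constant $C$ independent of $m$ \cite[\S2.3]{BBK}. Suppose that
finitely many functions $c(m,s)$, holomorphic near $s=0$, satisfy
$\sum_mc(m,s)\sigma_m(1+2s)=0$. Differentiating this relation gives
\begin{equation}\label{lim}
\lim_{s\to0}\sum_mc(m,s)\Phi_m(z,1+s)=2\sum_mc(m,0)G_m(z).
\end{equation}

Let $g_i$ be Green functions with singularities $-\log|\cdot|^2$ along
properly intersecting divisors $Z_i$ on $X$, and let
$c_1(g_i)=dd^cg_i+\delta_{Z_i}$. We put
\[
[g_1,g_2,g_3]=\frac12\Big(\int_Xg_1\,c_1(g_2)\wedge c_1(g_3)
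+\int_{Z_1}g_2\,c_1(g_3)+g_3(Z_1\cdot Z_2)\Big).
\]
If the $T(m_i)$ intersect properly and $T(m_2)$ is compact, then
\cite[Theorem 3.3]{BBK} gives
\begin{equation}\label{star}
\hT(m_1)\cdot\hT(m_2)\cdot\hT(m_3)
=(m_1,m_2,m_3)_\fin+[2G_{m_1},2G_{m_2},2G_{m_3}].
\end{equation}
The first term on the right is the intersection number of the Zariski
closures $\cT(m_i)$ at the finite places.

\subsection{Vector valued modular forms}

Let $\rho$ be the Weil representation of $\SL_2(\Z)$ on
$\C[L'/L]=\bigoplus\C\fe_\mu$. The map $F\mapsto\sum_\mu F_\mu(D\tau)$
identifies the modular forms of weight $2$ for $\rho$ with $M_2^+(D,\chi)$
\cite{BB}. Let $\langle\ ,\ \rangle$ be the Petersson product over
$\SL_2(\Z)\backslash\HH$. If a cusp form $F$ corresponds to $g$, then
$\langle F,F\rangle=\frac D2(g,g)$. Indeed, $F_0|S=D^{-1/2}g(\tau/D)$ gives
$(F_0,F_0)=D(g,g)$. On the other hand the even part of $\rho$ is
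irreducible of dimension $(D+1)/2$, so Schur's lemma gives
$(F_0,F_0)=2\langle F,F\rangle$.

For $f\in\mathcal B$ let $\vec f$ correspond to $f+\bar f$. Its coefficient
of index $(D^{r-1}m_0,\mu)$, where $D\nmid m_0$, is
\begin{equation}\label{coef}
a_f(m_0)\quad(r=0),\qquad
a_f(m_0)D^{r/2}\big(\alpha_f^r+\chi(m_0)\alpha_f^{-r}\big)\quad(r>0).
\end{equation}
The form corresponding to $2\hA$ has the coefficient $\hT(m)$ of index
$(m/D,\mu)$ if $\chi(m)=1$. Its product with $\vec f$ equals $2D\,\hTh_f$.

The Eisenstein series for $\rho$ has the following expansion. With
$y=\Im\tau$, and with $(c,d)$ the lower row of $\gamma$,
\begin{equation}\label{eis1}
\sum_{c>0,\ (c,d)=1}\frac{\rho(\gamma)^{-1}\fe_0}{(c\tau+d)^2|c\tau+d|^{2s}}
=\sum_{n,\mu}b(n,\mu;s)\,\xi(y,n;s)\,\e(n\Re\tau)\,\fe_\mu ,
\end{equation}
where for $n=m/D>0$
\begin{align}
\xi(y,n;s)&=-\frac{(2\pi)^{2+2s}e^{-2\pi ny}}{\Gamma(2+s)\Gamma(s)}
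\int_0^\infty e^{-4\pi yr}(r+n)^{1+s}r^{s-1}\,dr,\label{xi}\\
\sum_\mu b(n,\mu;s)&=\frac{m^{-1-s}\sigma_m(1+2s)}{\sqrt D\,L(2+2s,\chi)} .
\label{b}
\end{align}
Up to the factor $\sqrt D\,\zeta(1+2s)$, the singular series \eqref{b} is
the one evaluated in \cite[Lemma 2.10]{BBK}.

For $\chi(m)=1$ and $n=m/D$ we define
\[
P_m(\tau,s)=\frac{(4\pi n)^{1+s}}{\Gamma(1+s)}
\sum_{\gamma\in\Gamma_\infty\backslash\SL_2(\Z)}
\Big(y^s\e(n\tau)\frac{\fe_\mu+\fe_{-\mu}}2\Big)\Big|_{2,\rho}\gamma ,
\]
where $\Gamma_\infty$ contains $-1$. Let $F$ have weight $2$ and moderate
growth, and let $a(y)\e(n\tau)$ be its term of index $(n,\mu)$. For large
$\Re s$, unfolding gives
$\langle F,P_m(\cdot,\bar s)\rangle=\int_0^\infty a\,d\varpi_{m,s}$ with
\[
d\varpi_{m,s}=\frac{(4\pi n)^{1+s}}{\Gamma(1+s)}e^{-4\pi ny}y^s\,dy .
\]
This measure has total mass one.

\begin{lemma}\label{poin}
The series $P_m(\tau,s)$ continues holomorphically to $\Re s>-1/4$. Its
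value at $s=0$ is the cusp form representing the coefficient of index
$(n,\mu)$. As $y\to\infty$ we have, locally uniformly in $s$,
\[
P_m(\tau,s)=\sum_{j=0}^J\kappa_j(s)\,\sigma_m(1+2s+2j)\,y^{-1-s-j}\fe_0
+O(y^{-2-J-\Re s}),
\]
with functions $\kappa_j$ that do not depend on $m$.
\end{lemma}

\begin{proof}
The first two assertions and the exponential decay of the non-constant
terms follow from the Fourier expansion and Weil's bound for Kloosterman
sums. This is Hecke's classical argument, cf.\ \cite{Za},
\cite[IV.6]{GZ}. For the constant term write
$\gamma\tau=a/c-1/(c^2(\tau+d/c))$ and expand the exponential of the second
summand. After the substitution $\gamma\mapsto-\gamma^{-1}$, the sum over
$c$ and $d\bmod c$ in the $j$-th term is $b(n,\mu;s+j)$. It is multiplied
by $n^{1+s+j}y^{-1-s-j}$ and by a factor independent of $m$. Now use
\eqref{b}.
\end{proof}

Let $c=(c(m))$ be a real vector supported on finitely many anisotropic $m$.
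We call it \emph{cuspidal} if $\sum c(m)\sigma_m(1)=0$. We write $T_c$,
$G_c$, $\hT_c$, $P_c$ for the corresponding combinations of $T(m)$, $G_m$,
$\hT(m)$, $P_m(\tau,0)$. For cuspidal $c$ the modularity of $\hA$ shows that
\begin{equation}\label{rep}
P_c=\vec f\quad\Longrightarrow\quad\hT_c=2D\,\hTh_f .
\end{equation}
We also need the Fourier expansion of $G_c$ for cuspidal $c$, see
\cite[\S3.3 and Theorem 7]{Br} and \cite{Za}. The function
$G_c(\tau,\tau)$ and its derivatives decay exponentially as
$\Im\tau\to\infty$, and the curvature is a Doi-Naganuma lift. Namely, if
$a(n,\mu)$ are the coefficients of $P_c$, then $c_1(2G_c)=\eta+\bar\eta$
with
\begin{equation}\label{dn}
\eta=-i\sum_{\substack{\nu\in\mathfrak d^{-1}\\ \nu>0>\nu'}}\sum_{r\ge1}
r\,a(-\nu\nu',\nu)\,\e(r\nu z_1+r\nu'\bar z_2)\,dz_1\wedge d\bar z_2 .
\end{equation}

\section{Density of anisotropic divisors}

Suppose that $f,g\in\mathcal B$ and that $g$ is the twist of $f$ by a
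Dirichlet character $\psi$. Then $\psi$ is unramified outside $D$ and
$\psi^2=1$, so $\psi\in\{1,\chi\}$. Moreover $f\otimes\chi=\bar f$ differs
from $f$, because a form of weight two has no self-twist by a non-trivial
even character. In particular $f$ has no complex multiplication. We fix a
set $\mathcal B_0$ of representatives for the pairs $\{f,\bar f\}$.

\begin{lemma}\label{indep}
Let $N\ge1$ and $J\ge0$. The functions $p\mapsto a_f(p)$ for
$f\in\mathcal B_0$ and $p\mapsto\sigma_p(1+2j)$ for $0\le j\le J$ are
linearly independent on every set containing almost all primes
$p\equiv-1\pmod{ND}$.
\end{lemma}

\begin{proof}
We have $\sigma_p(1+2j)=2(p^{1+j}+p^{-j})$ and $|a_f(p)|\le2\sqrt p$, so a
relation can only involve the $a_f$. The Rankin-Selberg function
$L(s,f\otimes\bar g\otimes\psi)$ has a simple pole at $s=2$ if
$g=f\otimes\psi$, and is finite and non-zero there otherwise. Since
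$\chi(-1)=1$, orthogonality of characters gives, for $f,g\in\mathcal B_0$
and $s\downarrow2$,
\[
\sum_{p\equiv-1\ (ND)}a_f(p)\overline{a_g(p)}\,p^{-s}
=\frac{2\delta_{f,g}}{|(\Z/ND)^\times|}\log\frac1{s-2}+O(1).\qedhere
\]
\end{proof}

\begin{definition}
A triple $(m_1,m_2,m_3)$ of pairwise coprime anisotropic integers is
\emph{admissible} if every positive semi-definite half-integral matrix with
this diagonal is non-singular.
\end{definition}

The curves of an admissible triple have no common point, because the
vectors $x$ with $R(x,z)=0$ form a positive definite plane.

\begin{proposition}\label{move}
For every $J\ge0$ there are finite sets $I_1,I_2,I_3$ with the following
properties.
\begin{enumerate}
\item[i)] All triples in $I_1\times I_2\times I_3$ are admissible.
\item[ii)] For each $i$, the functions $a_f(m)$, $f\in\mathcal B_0$, and
$\sigma_m(1+2j)$, $0\le j\le J$, form a basis of $\R^{I_i}$.
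\end{enumerate}
\end{proposition}

\begin{proof}
By \cite{Se}, $a_f(p)\ne0$ for a set of primes of density one. Given $N$,
we can therefore choose a product $m_0$ of two distinct inert primes, prime
to $N$, with $a_f(m_0)\neq0$ for all $f$. For split $p$ we have
$a_f(m_0p)=a_f(m_0)a_f(p)$ and
$\sigma_{m_0p}=\frac12\sigma_{m_0}\sigma_p$, and $\sigma_{m_0}(1+2j)\ne0$.
Lemma \ref{indep} now gives a set $I(N)$ of integers $m_0p$, with
$p\equiv-1\pmod{ND}$, which satisfies (ii).

Take $I_1=I(1)$, and $I_2=I(N)$ with $N$ the product of the elements of
$I_1$. Take $I_3=I(N')$, where $N'$ is divisible by all the positive
numbers $4m_1m_2-t^2$ with $m_i\in I_i$ and $t\in\Z$. Suppose that a
singular positive semi-definite half-integral matrix has diagonal
$(m_1,m_2,m_0p)$ in $I_1\times I_2\times I_3$. As $m_1m_2$ is not a square,
its upper left block is a positive definite binary form. This form
represents $m_0p$ over $\Q$. Its discriminant is negative and divides
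$p+1$, hence is a non-residue modulo $p$. So all its non-zero values have
even $p$-adic valuation, a contradiction.
\end{proof}

\section{A Siegel Eisenstein series of genus three}

Let $\rho_3$ be the Weil representation of $\operatorname{Sp}_6(\Z)$ on
$\C[(L'/L)^3]$. For $Z$ in the Siegel upper half space, with $Y=\Im Z$, put
\[
\cE(Z,s)=\sum_\gamma\frac{\det(Y)^s\,\rho_3(\gamma)^{-1}\fe_0}
{j(\gamma,Z)^2\,|j(\gamma,Z)|^{2s}} .
\]
Here $\gamma$ runs through $\operatorname{Sp}_6(\Z)$ modulo the Siegel
parabolic subgroup, and $j$ is the usual factor of automorphy. This is the
incoherent series attached to $L$ at the finite places and to a positive
definite space at infinity. It continues meromorphically with moderate
growth, and it vanishes at $s=0$ \cite[\S2]{Ku}. We write
\[
H(Z)=-\frac{\zeta_K(-1)}4\,\frac{\partial\cE}{\partial s}(Z,0)
=\sum_{\mu\in(L'/L)^3}\sum_Th(T,\mu;Y)\,\e(\tr TZ)\,\fe_\mu .
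\]
The symmetric matrix $T$ is congruent to the moment matrix $Q(\mu)$ modulo
half-integral matrices. In particular $DT$ is half-integral. Petersson
products will refer to the restriction to
$Z=\operatorname{diag}(\tau_1,\tau_2,\tau_3)$.

\begin{proposition}\label{garrett}
For $f_1,f_2,f_3\in\mathcal B$ we have
\[
\langle H,\vec f_1\otimes\vec f_2\otimes\vec f_3\rangle
=\frac{D^3}{32\pi^5}\Re L'(2,f_1\otimes f_2\otimes f_3).
\]
\end{proposition}

\begin{proof}
We unfold $\cE$ as in \cite{Ga}, \cite{PR}. Only the open orbit of
$\SL_2(\Q)^3$ on the cosets $\gamma$ contributes against cusp forms. The
stabilizer of a point of this orbit lies in a unique Borel subgroup, and
$\SL_2(\Z)^3$ is transitive on the rational Borel subgroups. The cosets
belonging to the standard one are those with
\[
j(\gamma,Z)=c\,Z[a]+d,\qquad c>0,\quad(c,d)=1,
\]
where $a\in\Z^3/\{\pm1\}$ is primitive and $a_1a_2a_3\ne0$. For fixed $a$,
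the sum over $(c,d)$ is $\det(Y)^s$ times \eqref{eis1}, evaluated at
$\tau=\sum a_i^2\tau_i$ and with $\fe_\mu$ replaced by
$\fe_{(a_1\mu,a_2\mu,a_3\mu)}$.

We integrate over $(\Gamma_\infty\backslash\HH)^3$. With
$y=\sum a_i^2y_i$, formula \eqref{xi} and the beta integral give
\begin{gather*}
\int_{\R_{>0}^3}(y_1y_2y_3)^s\,\xi(y,n;s)\,e^{-2\pi ny}\,dy_1dy_2dy_3
=-\frac{\beta(s)}{|a_1a_2a_3|^{2+2s}\,n^{2+s}},\\
\beta(s)=\frac{\Gamma(1+s)^3}{(16\pi)^{1+s}\,\Gamma(2+2s)} .
\end{gather*}
Let $A_i(n,\mu)\in\R$ be the coefficients of $\vec f_i$. Then
$\langle\cE(\cdot,s),\vec f_1\otimes\vec f_2\otimes\vec f_3\rangle$ equals
\begin{equation}\label{dir}
-4\beta(s)\sum_{\substack{a_i>0\\ (a_1,a_2,a_3)=1}}\ \sum_{n>0,\ \mu}
\frac{b(n,\mu;s)\prod_iA_i(na_i^2,a_i\mu)}{(a_1a_2a_3)^{2+2s}\,n^{2+s}} .
\end{equation}
Insert \eqref{coef} and \eqref{b}, and take out the factor
$D^{3/2+s}/L(2+2s,\chi)$. At a prime $p$ put $w=p^{-1/2-s}$,
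$j=v_p(Dn)$ and $l_i=v_p(a_i)$. For $p\ne D$ the local sum is
\[
\sum_{j\ge0}\ \sum_{\min l_i=0}w^{j+2\sum l_i}
\sum_{r=0}^j\big(\chi(p)w^2\big)^r
\prod_i\frac{a_{f_i}(p^{j+2l_i})}{p^{j/2+l_i}}
=(1-w^4)\,L_p(2+s,f_1\otimes f_2\otimes f_3).
\]
This is the unramified computation of \cite{Ga}, \cite{PR}. The case
$\chi(p)=-1$ follows from the case $\chi(p)=1$ by rescaling the Satake
parameters and $w$ by fourth roots of unity.

At $p=D$ the local sum depends on $\varepsilon=\chi(m_0)$, where
$Dn=D^jm_0$. Write $\alpha^r=\prod\alpha_{f_i}^{r_i}$ and
$|r|=\sum|r_i|$. By \eqref{coef} the sum is
\[
\sum_r\varepsilon^{\#\{i:\,r_i<0\}}
\big(w^{|r|-2\min|r_i|}+\varepsilon w^{|r|}\big)\alpha^r ,
\]
taken over $r\in\Z^3$ with $r_1\equiv r_2\equiv r_3\pmod2$; here
$|r_i|=j+2l_i$. Let $e$ run through the four sign vectors with
$e_1e_2e_3=1$, and put $d(r)=\max_e(-e\cdot r)$. Then $d(r)$ equals
$|r|-2\min|r_i|$ if $r_1r_2r_3\ge0$, and $|r|$ otherwise. So the local sum
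is $S(\alpha)+\varepsilon S(\alpha^{-1})$ with
$S(\alpha)=\sum_rw^{d(r)}\alpha^r$. Every $r$ is uniquely of the form
$\sum n_ee$ with integers $n_e$ of minimum zero. Since
$e\cdot r=4n_e-\sum_{e'}n_{e'}$, we have $d(r)=\sum n_e$. Hence
\[
S(\alpha)=(1-w^4)\prod_e(1-\alpha^ew)^{-1}.
\]
The factor $\varepsilon$ twists the remaining Euler product by $\chi$.
Thus \eqref{dir} equals
\[
-4\beta(s)D^{3/2+s}\,
\frac{L(2+s,f_1\otimes f_2\otimes f_3)
+L(2+s,\bar f_1\otimes\bar f_2\otimes\bar f_3)}
{L(2+2s,\chi)\,\zeta(2+4s)} .
\]
The numerator vanishes at $s=0$ because $\cE$ does. We differentiate and
use $\zeta_K(2)=4\pi^4D^{-3/2}\zeta_K(-1)$.
\end{proof}

\section{Star products}

\subsection{Kudla's Green functions}

\begin{lemma}\label{count}
If $m$ is anisotropic and $\epsilon>0$, then
$\sum_{x\in\Omega_m}(1+u(x,z))^{-1-\epsilon}$ is bounded on $X$ and tends
to zero at the cusps.
\end{lemma}

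\begin{proof}
If $z$ has distance $r$ from the curve of $x$, then
$1+2u=\cosh(\sqrt2r)$. The set $\Omega_m$ consists of finitely many orbits,
and each stabilizer acts cocompactly on its curve. So the number of curves
within distance $r$ of $z$ is at most a constant times the number of
points, in finitely many fixed orbits on $\HH^2$, within distance
$r+O(1)$ of $z$. These orbits are uniformly discrete. By comparing volumes,
the number is $O((1+r)e^{\sqrt2r})$ uniformly in $z$. Finally
$\min_xu(x,z)$ tends to infinity at the cusps.
\end{proof}

Call a function on $X$ \emph{tame} if near the cusps it is bounded,
together with its first and second derivatives in the invariant metric. Let
the $g_i$ be tame Green functions for compact divisors. Adding a smooth
tame function $v$ to $g_i$ changes $[g_1,g_2,g_3]$ by
\begin{equation}\label{var}
\frac12\int_Xv\,c_1(g_j)\wedge c_1(g_k),\qquad\{i,j,k\}=\{1,2,3\}.
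\end{equation}
This follows from Green's formula on $X$ and on $Z_1$. There are no
boundary terms, since the volume of a cusp cross-section tends to zero.

Let $\mathrm E_1(r)=\int_1^\infty e^{-rt}\,dt/t$. For anisotropic $m$ and
$y>0$, Kudla's Green function
\[
\Xi_m(z,y)=\sum_{x\in\Omega_m}\mathrm E_1\big(4\pi yR(x,z)\big)
\]
is tame by Lemma \ref{count}. Its curvature is
$\sum_x\varphi(\sqrt y\,x)$, where $\varphi(x)e^{-2\pi Q(x)}$ is the
Schwartz form of Kudla and Millson, and $\varphi(0)=-\omega$; see
\cite{KM}, \cite{Ku}, \cite{BY}.

In the rest of this subsection and in Section 5, $(m_1,m_2,m_3)$ is
admissible, $\mu=(\mu_1,\mu_2,\mu_3)$ is any choice of corresponding
classes, and $T$ has diagonal $(m_1,m_2,m_3)/D$. Thus $T$ is either
positive definite or has a negative eigenvalue. In the second case it may
be singular.

\begin{theorem}\label{arch}
For $Y=\operatorname{diag}(y_1,y_2,y_3)$ we have
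\[
\sum_{T\not>0}h(T,\mu;Y)
=[\Xi_{m_1}(\cdot,y_1),\Xi_{m_2}(\cdot,y_2),\Xi_{m_3}(\cdot,y_3)].
\]
\end{theorem}

\begin{proof}
We show that both sides have the same derivatives and vanish at infinity.

The lowering operator $F\mapsto-2iY(\partial F/\partial\bar Z)Y$ is
covariant from weight $2$ to the representation of $\mathrm U(3)$ of
highest weight $(2,2,0)$. It sends $\det(Y)^s$ to $s\det(Y)^sY$, and it
acts on Fourier coefficients by $h\mapsto Y(\partial h/\partial Y)Y$. Hence
it sends $\cE$ to $s\,\cE^-$, where $\cE^-$ is the Eisenstein series of
type $(2,2,0)$ with the same finite data. So it sends $H$ to
$-\frac14\zeta_K(-1)\cE^-(Z,0)$.

Define a Schwartz function $\phi$ on $V_\R^3$, depending on $z$, by
\[
\phi(x)\,\omega^2=\varphi(x_1)\wedge\varphi(x_2)\,
e^{-4\pi R(x_3,z)}\,e^{-2\pi\sum Q(x_i)} .
\]
It is even and invariant under the stabilizer of $z$, and $\phi(0)=1$. In
the Fock model it is a multiple of the square of the $2\times2$ determinant
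in the positive variables of $x_1,x_2$ \cite{KM}. So it is a highest weight
vector of weight $(2,2,0)$. The $\mathrm U(3)$-types of the degenerate
principal series have multiplicity one. Therefore the Siegel-Weil section
of $\phi$ is the section defining the $(3,3)$ entry of $\cE^-$. The other
entries come from the span of the $\mathrm U(3)$-translates of $\phi$.

We apply the regularized Siegel-Weil formula for $\operatorname{Sp}_6$ and
$\mathrm O(V)$ \cite{KRa}, \cite{Ic}. It says that the Eisenstein series of
a Schwartz function, at $s=0$, is twice the mean value over
$\mathrm O(V)(\Q)\backslash\mathrm O(V)(\mathbb A)$ of its regularized
theta function. The regularization consists in applying a suitable Hecke
operator on $\mathrm O(V)$ that fixes the constants. By Lemma \ref{count}
the $T$-th coefficient of the theta function is bounded. Its mean value is
therefore unchanged by this operator. The genus of $L$ has one class, and
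local automorphisms act on $L'/L$ by $\pm1$. So the mean value can be taken
over $X$. For diagonal $Y$ we obtain
\begin{equation}\label{sw}
y_3\frac{\partial}{\partial y_3}h(T,\mu;Y)=-\frac12\int_X
\sum_{\substack{x\in\mu+L^3\\ Q(x)=T}}
\varphi(\sqrt{y_1}x_1)\wedge\varphi(\sqrt{y_2}x_2)\,e^{-4\pi y_3R(x_3,z)},
\end{equation}
and likewise for $y_1$ and $y_2$. The sum of \eqref{sw} over $T$ converges
absolutely, and the terms with $T>0$ are empty. We have
$y\,\partial_y\Xi_m=-\sum_xe^{-4\pi yR(x,z)}$. By \eqref{var}, the sum of
\eqref{sw} is therefore $y_3\partial/\partial y_3$ of the right hand side
of the theorem.

The three compact curves have no common point. Hence
$\sum_iR(x_i,z)\ge\delta>0$ for all $z$ and all $x_i\in\Omega_{m_i}$.
Together with Lemma \ref{count} this has two consequences as $t\to\infty$.
First, the star product at $tY$ tends to zero. Second, for arbitrary
positive definite $Y$, the theta integrals above show that
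$\sum_T|(\partial h/\partial Y)(T,\mu;tY)|$ decays exponentially, locally
uniformly in $Y$.

If $T$ has a negative eigenvalue, choose $Y_0>0$ with $\tr TY_0<0$. Since
$H$ has moderate growth, $h(T,\mu;tY_0)\to0$. Integrating along the segment
from $tY_0$ to $tY$, we find $h(T,\mu;tY)\to0$ for every $Y>0$. The theorem
follows by integrating \eqref{sw} and its two analogues along the ray $tY$,
$t\ge1$, and summing over $T$.
\end{proof}

\subsection{Passage to automorphic Green functions}

The two kinds of Green functions are related by holomorphic projection,
compare \cite{GZ}, \cite{ES}. For anisotropic $m$ and $\Re s>0$ put
\begin{gather*}
g_m(z,s)=\int_0^\infty\Xi_m(z,y)\,d\varpi_{m,s}(y)
=\sum_{x\in\Omega_m}\psi_s\big(u(x,z)\big),\\
\psi_s(u)=\int_1^\infty(1+tu)^{-1-s}\,\frac{dt}t .
\end{gather*}
By Lemma \ref{count} this is a tame Green function for $T(m)$, and it is
holomorphic in $s$.

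\begin{lemma}\label{conv}
Let $c(m,s)$ be as in \eqref{lim}, real for real $s$ and supported on
anisotropic $m$. Put $g(s)=\sum c(m,s)g_m(\cdot,s)$. As $s\downarrow0$, the
smooth function $g(s)-2\sum c(m,s)G_m$ tends to zero locally uniformly with
all derivatives. Near the cusps, $g(s)$ and $c_1(g(s))$ are bounded
uniformly in $s$.
\end{lemma}

\begin{proof}
We have $\psi_0(u)=\log(1+1/u)=2\mathsf Q_0(1+2u)$. Comparing leading terms
as $u\to\infty$, we may write
\[
\psi_s(u)=\frac{\Gamma(2+2s)}{(1+s)\Gamma(1+s)^2}\,2\mathsf Q_s(1+2u)+r_s(u).
\]
Here $r_0=0$, and $(u\partial_u)^kr_s=O(u^{-2})$ for each $k$, uniformly
for $u\ge1$ and small $s\ge0$. By Lemma \ref{count} the sum of the $r_s$ is
uniformly tame, and it tends to zero away from the divisors. The other part
is a multiple of $\Phi(s)=\sum c(m,s)\Phi_m(\cdot,1+s)$, which tends to
$2\sum c(m,0)G_m$ by \eqref{lim}. Near a given point we treat the finitely
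many singular terms separately, using that $\psi_s(u)+\log u$ is smooth in
$(u,s)$. Elliptic regularity for the remaining eigenfunction gives the
first assertion.

For $s>0$ the function $\Phi(s)$ tends to zero at the cusps by Lemma
\ref{count}, and its Laplace eigenvalue is positive. By the maximum
principle it is bounded on a fixed cusp neighborhood by its values on the
compact boundary. These are bounded as $s\downarrow0$. Interior elliptic
estimates on $\HH^2$ then bound the derivatives.
\end{proof}

\section{Intersections at the finite places}

\subsection{The moduli interpretation}

Since $\mathfrak d$ has a totally positive generator, the moduli stack
$\mathcal H$ over $\Z$ parametrizes abelian surfaces $A$ with an
$\OK$-action and an $\OK$-linear principal polarization $\theta$. It is
regular, and its fibers are irreducible \cite[\S5.1]{BBK}. We give $\NS(A)$
the quadratic form $Q(x)=-\frac12x\cdot x$. It contains the maximal binary
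lattice $\Lambda=\OK\theta$. Over $\C$, the orthogonal complement of
$\Lambda$ in $H^2(A,\Z)$ is $L$, and this identifies $\Lambda'/\Lambda$
with $L'/L$. Choose $\nu_i\in\Lambda'$ representing $\mu_i$.

Consider the stack of pairs $(A,x_i)$, where $x_i=\nu_i+v_i\in\NS(A)$ with
$v_i\perp\Lambda$ and $Q(v_i)=m_i/D$ (cf.\ \cite{KR}, \cite{Ya}). It is
finite and unramified over $\mathcal H$, and its complex fiber gives
$T(m_i)$. Locally it is cut out by one equation, since
$H^2(A,\mathcal O_A)$ has rank one. The endomorphism $\theta^{-1}x_i$ and
$\OK$ generate an order in the quaternion division algebra $(D,m_i)$. So
the stack is proper over $\Z$ and contains no fiber of $\mathcal H$. It
therefore defines the divisor $\cT(m_i)$, and this divisor does not meet
the boundary.

On the fiber product of the three stacks, the moment matrix $T$ of
$(v_1,v_2,v_3)$ is positive semi-definite by the Hodge index theorem. By
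admissibility it is positive definite. Let $M=\Lambda+\sum\Z x_i$ be the
lattice of rank five determined by $T$. The part $\mathcal Z(T)$ of the
fiber product with given $T$ parametrizes abelian surfaces $A$ with an
isometric embedding $M\to\NS(A)$ that makes $\theta$ ample.

Let $U$ denote the hyperbolic plane. The ternary lattice $\Lambda+\Z x_i$
has half-discriminant $\pm m_i$. For every prime $\ell\nmid m_i$, including
$2$ and $D$, it defines a smooth conic over $\Z_\ell$, and so it contains
$U$. As the $m_i$ are coprime, we have for all $\ell$ a splitting
\[
M\otimes\Z_\ell=U\oplus M_\ell,\qquad\operatorname{rank}M_\ell=3.
\]
The even Clifford algebra $C^+(M_\Q)$ is a matrix algebra of size two over
a definite quaternion algebra $B$. This algebra ramifies at $\ell$ exactly
when $M_\ell$ is anisotropic, and this happens for at least one $\ell$.

\subsection{Comparison with the Eisenstein series}

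Let $\alpha_\ell$ denote the local representation density. There is a
polynomial $F_\ell$ with
\[
\alpha_\ell(M_\ell,U^{2+r})=(1-\ell^{-2}w)(1-\ell^{-2}w^2)F_\ell(w),
\qquad w=\ell^{-r}.
\]
We use two facts, both valid for all primes.
\begin{enumerate}
\item[(a)] If $M_\ell$ is isotropic, then $F_\ell(1)$ is the number of even
unimodular lattices in $U^2\otimes\Q_\ell$ that contain a fixed copy of
$M_\ell$. This holds because $\mathrm{SO}(U^2)(\Q_\ell)$ acts simply
transitively on the embeddings, and its integral points have volume
$(1-\ell^{-2})^2$.
\item[(b)] If $M_p$ is anisotropic, then $F_p(1)=0$. Let $\mathbb X_1$ and
$\mathbb X_2$ be formal groups of dimension one and height two over
$\bar{\mathbb F}_p$, and embed $M_p$ isometrically into
$\Hom(\mathbb X_1,\mathbb X_2)$. Then the universal deformation ring of
$(\mathbb X_1,\mathbb X_2,M_p)$ has length $-F_p'(1)$. This is the theorem
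of Gross and Keating \cite{GKe} in Kudla's formulation, see \cite{AR}.
\end{enumerate}

\begin{theorem}\label{finite}
For $T>0$ the coefficient $h(T,\mu;Y)$ is independent of $Y$, and
\[
\sum_{T>0}h(T,\mu;Y)=(m_1,m_2,m_3)_\fin .
\]
\end{theorem}

\begin{proof}
The coefficient of $\cE$ of index $(T,\mu)$ is the product of $D^{-3/2}$,
an archimedean Whittaker function, and the densities $\alpha_\ell(T,\mu;r)$
of representations of $T$ by $\mu+(L\oplus U^r)^3$, interpolated at $r=2s$
\cite{Ku}. By Siegel's integral formula, the Whittaker function at $s=0$ is
\[
\frac{(-2\pi i)^6}{2^3\,\pi^{3/2}\,\Gamma(2)\Gamma(\frac32)\Gamma(1)}\,
\e(\tr TZ)=-16\pi^4\,\e(\tr TZ).
\]
We compute $\alpha_\ell(M,U^{3+r})$ in two ways, embedding either $\Lambda$
or $U$ first. Every embedding of the maximal lattice $\Lambda$ is
primitive, and by Witt's theorem its complement is $L\oplus U^r$. The
vectors projecting to $\nu_i$ form the coset
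$\nu_i+\mu_i+(L\oplus U^r)$. Hence
\[
\alpha_\ell(\Lambda,U^{3+r})\,\alpha_\ell(T,\mu;r)
=\alpha_\ell(U,U^{3+r})\,\alpha_\ell(M_\ell,U^{2+r}).
\]
Counting embeddings modulo $\ell$ gives
\[
\alpha_\ell(\Lambda,U^{3+r})
=\frac{(1-\ell^{-3}w)(1-\ell^{-4}w^2)}{1-\chi(\ell)\ell^{-2}w},
\]
and the same formula holds for $U$ with $\chi(\ell)$ replaced by $1$. Thus
\[
\alpha_\ell(T,\mu;r)=(1-\chi(\ell)\ell^{-2}w)(1-\ell^{-2}w^2)F_\ell(w).
\]
At least one $F_\ell(1)$ vanishes. The functional equation of $\zeta_K$
therefore gives
\[
h(T,\mu;Y)=\frac d{ds}\Big|_{s=0}\prod_\ell F_\ell(\ell^{-2s}).
\]
This is zero unless $B$ ramifies at a single prime $p$, and then it equals
\begin{equation}\label{hT}
-2F_p'(1)\log p\,\prod_{\ell\ne p}F_\ell(1).
\end{equation}

At a geometric point of $\mathcal Z(T)$, the endomorphisms $\theta^{-1}x$,
$x\in M$, define an action of $C^+(M)$ on $A$. Since $C^+(M_\Q)$ is simple
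of dimension $16$, the surface $A$ is supersingular and
$\operatorname{End}^0(A)=C^+(M_\Q)$. So $\mathcal Z(T)$ is empty unless $B$
ramifies at a single prime $p$, and then it lies in characteristic $p$.

Assume this, and fix a supersingular $A_0$ over $\bar{\mathbb F}_p$ with
$\operatorname{End}^0(A_0)=C^+(M_\Q)$. The involution fixing all
$\theta^{-1}x$ is positive. It is the Rosati involution of a polarization,
which is unique up to $\Q_{>0}$. By the Skolem-Noether theorem, every point
of $\mathcal Z(T)$ has an equivariant quasi-isogeny to $A_0$, unique up to
$\Q^\times$. In particular its automorphism group is $\{\pm1\}$. The number
of points is therefore $\prod_\ell n_\ell$. Here $n_\ell$ counts the
homothety classes of $C^+(M)$-stable lattices $W$ in the rational Tate
module of $A_0$ that are self-dual up to a scalar. For $\ell=p$ we use
Dieudonn\'e lattices.

The plane $U\subset M\otimes\Z_\ell$ gives two orthogonal idempotents. They
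split $W$ as $W_1\oplus W_2$, with summands of rank two and equal covolume.
The only remaining condition is $M_\ell\subset\Hom(W_1,W_2)$. For
$\ell\ne p$, the map $W\mapsto\Hom(W_1,W_2)$ is a bijection from homothety
classes onto the lattices in (a). So $n_\ell=F_\ell(1)$. For $\ell=p$ the
lattices $W_i$ form a chain, and $\Hom(W_1,W_2)$ is always the maximal
lattice of the anisotropic quaternary space. The condition is then
automatic, and $n_p=2$.

The same idempotents split $A[p^\infty]$ as
$\mathbb X_1\times\mathbb X_2$. The principal quasi-polarizations of the
two factors lift to every deformation. By the Serre-Tate theorem, deforming
a point of $\mathcal Z(T)$ is therefore the same as deforming
$(\mathbb X_1,\mathbb X_2,M_p)$. By (b), each point has length $-F_p'(1)$.
In particular the three Cartier divisors meet properly, and their
intersection multiplicities are these lengths. So $\mathcal Z(T)$
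contributes \eqref{hT}.
\end{proof}

\section{Arithmetic intersection numbers}

\subsection{Three cuspidal classes}

\begin{proof}[Proof of Theorem A]
Let $f_1,f_2,f_3\in\mathcal B$. Choose $J$ such that
$H=O((y_1y_2y_3)^J)$ on the cube of the standard fundamental domain, and
let $I_1,I_2,I_3$ be as in Proposition \ref{move}. By part (ii) and
\eqref{coef}, the linear equations
\[
\sum_{m\in I_i}c_i(m,s)P_m(\tau,0)=\vec f_i,\qquad
\sum_{m\in I_i}c_i(m,s)\sigma_m(1+2s+2j)=0\quad(0\le j\le J)
\]
have a unique meromorphic solution. It is holomorphic at $s=0$ and real for
real $s$. Put
\[
P_i(s)=\sum_mc_i(m,s)P_m(\cdot,s),\qquad
g_i(s)=\sum_mc_i(m,s)g_m(\cdot,s).
\]
Theorems \ref{arch} and \ref{finite} compute the Fourier coefficients of
the restriction of $H$ that are indexed by $I_1\times I_2\times I_3$.
Unfolding for large $\Re s$ therefore gives
\begin{multline}\label{main}
\big\langle H,P_1(\bar s)\otimes P_2(\bar s)\otimes P_3(\bar s)\big\rangle\\
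=\sum_{m_1,m_2,m_3}(m_1,m_2,m_3)_\fin\prod_ic_i(m_i,s)
+[g_1(s),g_2(s),g_3(s)].
\end{multline}
The integrals over the $y_i$ commute with the star product by Lemma
\ref{count}.

By Lemma \ref{poin} we have $P_i(s)=O(y^{-2-J-\Re s})$. So the left hand
side is meromorphic for $\Re s>-1/4$, with the value
$\langle H,\vec f_1\otimes\vec f_2\otimes\vec f_3\rangle$ at $s=0$. The
right hand side is meromorphic for $\Re s>0$, so \eqref{main} holds there.
Now let $s\downarrow0$, and write $c_i=c_i(\cdot,0)$. By Lemma \ref{conv},
formula \eqref{var} and dominated convergence, the star product tends to
$[2G_{c_1},2G_{c_2},2G_{c_3}]$. With \eqref{star} and \eqref{rep} we obtain
\[
\langle H,\vec f_1\otimes\vec f_2\otimes\vec f_3\rangle
=\hT_{c_1}\cdot\hT_{c_2}\cdot\hT_{c_3}
=8D^3\,\hTh_{f_1}\cdot\hTh_{f_2}\cdot\hTh_{f_3}.
\]
The theorem follows from Proposition \ref{garrett}.
\end{proof}

\subsection{Two cuspidal classes}

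Let $\Delta$ be the discriminant function, and put
$l(\tau)=-\frac16\log\big(|\Delta(\tau)|(4\pi y)^6\big)$. For a cuspidal
vector $c$ we restrict $c_1(2G_c)$ to the diagonal and define
\[
\mathcal I(c)=\int_{\SL_2(\Z)\backslash\HH}l\cdot c_1(2G_c).
\]
Let $p$ be $1$, or a split prime dividing no element of the support of $c$.
Write $pc$ for the cuspidal vector with the entry $c(m)$ at $pm$.

\begin{proposition}\label{height}
If $c$ is rational, then
$\hT_c\cdot\hT(p)\cdot\ho\equiv\mathcal I(pc)\pmod{\Q\log p}$.
\end{proposition}

\begin{proof}
By \cite[Theorem 4.8]{BBK} we can represent $\ho$ by a Borcherds product
whose divisor meets $T(p)$ and $T_c$ properly and avoids their
intersection. We apply \eqref{star} with $T(p)$ first and $T_c$ second. The
integral over $X$ vanishes, because $c_1(2G_c)\wedge\omega=0$ by
\eqref{dn}.

The other terms are computed on the modular curve $Y_0(p)$. By
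\cite[\S\S3.3, 5.2]{BBK} there is a morphism $\iota$ from its model over
$\Z[1/p]$, birational onto $\cT(p)$, which pulls back $\ho$ to the metrized
bundle of modular forms of weight two. The divisor $\iota^*\cT(m)$ is
finite over $\Z[1/p]$ for anisotropic $m$. Its height can therefore be
computed with the nowhere vanishing section $\Delta$. This gives
\[
\hT_c\cdot\hT(p)\cdot\ho\equiv l(\iota^*T_c)
+\int_{Y_0(p)}\iota^*(G_c\,\omega)\pmod{\Q\log p}.
\]

We claim that for prime $p$ the trace of $\iota^*G_c$ to $Y_0(1)$ is
$G_{pc}(\tau,\tau)$. Let $\mathfrak p$ be a prime above $p$. By
\cite[\S3.3]{BBK}, $\iota^*\Phi_m$ is the part of the series
$\Phi_{pm}((\tau,\tau),s)$ in which the first row of $x$ vanishes modulo
$\mathfrak p$. Every $x\in\Omega_{pm}$ has rank one modulo $\mathfrak p$.
So it satisfies exactly one of the $p+1$ translates of this condition under
$\SL_2(\Z)$. The claim now follows from \eqref{lim}, and it implies the
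corresponding statement for the divisors.

On the diagonal we have $2dd^cl=\omega$, and $G_{pc}$ decays exponentially.
Green's formula therefore gives
$l(T_{pc})+\int G_{pc}\,\omega=\mathcal I(pc)$.
\end{proof}

\begin{proof}[Proof of Theorem B]
The case $p=1$ of Proposition \ref{height} says that
$\mathcal I(c)=\hT_c\cdot\hT(1)\cdot\ho$. By linearity this holds for all
real cuspidal $c$. Put $\lambda_f=\hTh_f\cdot\hT(1)\cdot\ho$. For rational
cuspidal $c$ consider
\[
\hT_c\cdot\hA\cdot\ho-\sum_{f\in\mathcal B}\sum_mc(m)t_f(m)\lambda_f\,f
\ \in M_2^+(D,\chi).
\]
By Proposition \ref{height} and \eqref{dec}, its $p$-th coefficient lies in
$\Q\log p$ for almost all split $p$. As in \cite[\S6.2]{BBK}, we use that
the numbers $\log p$ are linearly independent over $\Q$. The coefficients
of a modular form span a finite dimensional $\Q$-vector space, so almost
all of these coefficients are zero. By Lemma \ref{indep} the form vanishes.
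By linearity it also vanishes for real $c$. By Proposition \ref{move} and
\eqref{rep} we may take $P_c=\vec f/2D$ and $\hT_c=\hTh_f$. This gives
$\hTh_f\cdot\hA\cdot\ho=\frac12\lambda_f(f+\bar f)$. It proves the first
assertion and shows that
\begin{equation}\label{half}
\hTh_f^2\cdot\ho=\tfrac12(f,f)\,\lambda_f .
\end{equation}

To compute $\lambda_f$ take $P_c=\vec f$, so that
$\mathcal I(c)=2D\lambda_f$. We use Asai's integral \cite{As}. Let
$E(\tau,s)=y^s+\cdots$ be the real analytic Eisenstein series for
$\SL_2(\Z)$, and let $A(n,\mu)$ be the coefficients of $\vec f$. By
\eqref{dn}, the constant term of $c_1(2G_c)$ on the diagonal is
\[
-4\sum_{r,n\ge1}r\,A(n^2/D,n/\sqrt D)\,e^{-4\pi rny/\sqrt D}\,dx\,dy .
\]
By \eqref{coef} we have
$\sum_nA(n^2/D,n/\sqrt D)\,n^{-s-1}=L(s+1,\Sym^2f)/\zeta(2s)$, including
the Euler factor at $D$. Unfolding gives
\[
\mathcal R(s):=\int E(\tau,s)\,c_1(2G_c)
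=-4\,\Gamma(s+1)\Big(\frac{\sqrt D}{4\pi}\Big)^{s+1}
\frac{\zeta(s)L(s+1,\Sym^2f)}{\zeta(2s)} .
\]
Comparing residues at $s=1$, we find
\[
d:=\int c_1(2G_c)=-\frac D{2\pi^3}L(2,\Sym^2f).
\]
Kronecker's limit formula reads
\begin{gather*}
E(\tau,s)=\phi_0(s)-\frac1{2\pi}\log\big(y^6|\Delta(\tau)|\big)+O(s-1),\\
\phi_0(s)=\frac{\sqrt\pi\,\Gamma(s-\frac12)\,\zeta(2s-1)}
{\Gamma(s)\,\zeta(2s)},
\end{gather*}
and $\phi_0$ has residue $3/\pi$ at $s=1$. Consequently
\[
\mathcal I(c)=\Big(\frac{\mathcal R}{\phi_0}\Big)'(1)-d\log4\pi
=d\left(\frac{L'(2,\Sym^2f)}{L(2,\Sym^2f)}+1+2\Gamma'(1)
+\log\frac{\sqrt D}{4\pi^2}\right).
\]
Together with \eqref{half} this proves the theorem.
\end{proof}

\begin{proof}[Proof of Theorem C]
Expand the product by means of \eqref{dec}, and insert \eqref{old} and
Theorems A and B. The factor $2$ accounts for the two terms $g=f$ and
$g=\bar f$ in Theorem B.
\end{proof}

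\begin{thebibliography}{BBK}
\bibitem[AR]{AR} \emph{ARGOS seminar on intersections of modular
correspondences}, Ast\'erisque 312 (2007).
\bibitem[As]{As} T. Asai, On certain Dirichlet series associated with
Hilbert modular forms and Rankin's method, Math. Ann. 226 (1977).
\bibitem[Br]{Br} J. H. Bruinier, Borcherds products and Chern classes of
Hirzebruch-Zagier divisors, Invent. Math. 138 (1999).
\bibitem[BB]{BB} J. H. Bruinier and M. Bundschuh, On Borcherds products
associated with lattices of prime discriminant, Ramanujan J. 7 (2003).
\bibitem[BBK]{BBK} J. H. Bruinier, J. I. Burgos Gil and U. K\"uhn,
Borcherds products and arithmetic intersection theory on Hilbert modular
surfaces, Duke Math. J. 139 (2007). Numbering refers to the 2004 revision
of arXiv:math/0310201.
\bibitem[BH]{BH} J. H. Bruinier and B. Howard, Arithmetic volumes of
unitary Shimura varieties, arXiv:2105.11274.
\bibitem[BY]{BY} J. H. Bruinier and T. Yang, Arithmetic degrees of special
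cycles and derivatives of Siegel Eisenstein series, J. Eur. Math. Soc. 23
(2021).
\bibitem[CZ]{CZ} R. C. Chen and B. Zhu, Arithmetic Siegel-Weil formula on
the product of modular curves, arXiv:2610.20575.
\bibitem[ES]{ES} S. Ehlen and S. Sankaran, On two arithmetic theta lifts,
Compos. Math. 154 (2018).
\bibitem[GS]{GS} L. Garcia and S. Sankaran, Green forms and the arithmetic
Siegel-Weil formula, Invent. Math. 215 (2019).
\bibitem[Ga]{Ga} P. Garrett, Decomposition of Eisenstein series: Rankin
triple products, Ann. of Math. 125 (1987).
\bibitem[GKe]{GKe} B. Gross and K. Keating, On the intersection of modular
correspondences, Invent. Math. 112 (1993).
\bibitem[GKu]{GKu} B. Gross and S. Kudla, Heights and the central critical
values of triple product $L$-functions, Compos. Math. 81 (1992).
\bibitem[GZ]{GZ} B. Gross and D. Zagier, Heegner points and derivatives of
$L$-series, Invent. Math. 84 (1986).
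\bibitem[HZ]{HZ} F. Hirzebruch and D. Zagier, Intersection numbers of
curves on Hilbert modular surfaces and modular forms of Nebentypus,
Invent. Math. 36 (1976).
\bibitem[H\"o]{Ho} F. H\"ormann, \emph{The geometric and arithmetic volume
of Shimura varieties of orthogonal type}, CRM Monograph Series 35 (2014).
\bibitem[HM]{HM} B. Howard and K. Madapusi Pera, Arithmetic of Borcherds
products, Ast\'erisque 421 (2020).
\bibitem[Ic]{Ic} A. Ichino, On the regularized Siegel-Weil formula,
J. Reine Angew. Math. 539 (2001).
\bibitem[Ku]{Ku} S. Kudla, Central derivatives of Eisenstein series and
height pairings, Ann. of Math. 146 (1997).
\bibitem[KM]{KM} S. Kudla and J. Millson, Intersection numbers of cycles on
locally symmetric spaces and Fourier coefficients of holomorphic modular
forms in several complex variables, Publ. Math. IH\'ES 71 (1990).
\bibitem[KRa]{KRa} S. Kudla and S. Rallis, A regularized Siegel-Weil
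formula: the first term identity, Ann. of Math. 140 (1994).
\bibitem[KR]{KR} S. Kudla and M. Rapoport, Arithmetic Hirzebruch-Zagier
cycles, J. Reine Angew. Math. 515 (1999).
\bibitem[LZ]{LZ} C. Li and W. Zhang, On the arithmetic Siegel-Weil formula
for GSpin Shimura varieties, Invent. Math. 228 (2022).
\bibitem[Li]{Li} X. Li, On the arithmetic Siegel-Weil formula for
orthogonal Shimura varieties over a general totally real field,
arXiv:2610.31173.
\bibitem[PR]{PR} I. Piatetski-Shapiro and S. Rallis, Rankin triple $L$
functions, Compos. Math. 64 (1987).
\bibitem[Se]{Se} J.-P. Serre, Quelques applications du th\'eor\`eme de
densit\'e de Chebotarev, Publ. Math. IH\'ES 54 (1981).
\bibitem[Te]{Te} U. Terstiege, Intersections of arithmetic
Hirzebruch-Zagier cycles, Math. Ann. 349 (2011).
\bibitem[Ya]{Ya} T. Yang, An arithmetic intersection formula on Hilbert
modular surfaces, Amer. J. Math. 132 (2010).
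\bibitem[YZZ]{YZZ} X. Yuan, S.-W. Zhang and W. Zhang, Triple product
$L$-series and Gross-Kudla-Schoen cycles, preprint.
\bibitem[Za]{Za} D. Zagier, Modular forms associated to real quadratic
fields, Invent. Math. 30 (1975).
\end{thebibliography}

\noindent 2020 \emph{Mathematics subject classification.} 11F41, 11F67,
11G18, 14G40.

\end{document}
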